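\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}

\title[Topologically non-algebraic singularities]{Existence of topologically non-algebraic singularities of analytic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A germ of an analytic map is topologically algebraizable when homeomorphisms of the source and of the target turn it into a germ with algebraic components. Every analytic function has this property. We prove that a continuum of germs $(\K^n,0)\to(\K^p,0)$, real or complex, lack it as soon as $n\ge3$ and $p\ge2$. The same argument yields analytic functions of $n\ge3$ variables which are not bi-Lipschitz equivalent to any Nash function. This answers a question of Parusi\'nski.
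\end{abstract}

\maketitle

Let $\K$ be $\R$ or $\C$. We study germs of analytic maps
\[
f:(\K^n,0)\longrightarrow(\K^p,0).
\]
Such a germ is \emph{Nash} when its components are algebraic over the field of rational functions. Two continuous germs $f$ and $F$ are \emph{topologically equivalent} when $F\circ h=\ell\circ f$ for some germs of homeomorphisms $h$ of $(\K^n,0)$ and $\ell$ of $(\K^p,0)$. They are \emph{bi-Lipschitz equivalent} when $h$ and $\ell$ can be taken bi-Lipschitz. The reference result on the subject concerns functions:

\begin{thm*}
\textbf{\emph{(Bilski, Parusi\'nski and Rond \cite{BPR})}} For every analytic germ $g:(\K^n,0)\to(\K,0)$ there is a germ of homeomorphism $h$ of $(\K^n,0)$ such that $g\circ h$ is a polynomial.
\end{thm*}

This extends Mostowski's theorem on germs of analytic sets \cite{Mos}, and Rond \cite{Ron} has shown that the coefficients of the polynomial can be taken algebraic. Two limitations are recorded in \cite[Section 6]{BPR}. An example of Whitney prevents $h$ from being a $C^1$ diffeomorphism. Besides, no homeomorphism of the source alone makes the map $x\mapsto(x,e^x-1)$ Nash, although this map, being an immersion, becomes linear after a change of coordinates in the target.

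Two questions remain. Is every analytic \emph{map} topologically equivalent to a polynomial, or at least to a Nash germ? Is every analytic function \emph{bi-Lipschitz} equivalent to such a germ? The second one is stated as an open problem in \cite[Section 3]{Par}. To our knowledge neither has been answered. We show that both answers are negative.

\begin{thm}\label{thm:maps}
Let $n\ge3$ and $p\ge2$. There is a continuum of analytic germs $(\K^n,0)\to(\K^p,0)$, pairwise topologically non-equivalent, none of which is topologically equivalent to a Nash germ. When $\K=\R$, none is topologically equivalent to a continuous semialgebraic germ.
\end{thm}

\begin{thm}\label{thm:lip}
Let $n\ge3$. There are analytic germs $(\K^n,0)\to(\K,0)$ which are not bi-Lipschitz equivalent to any Nash germ.
\end{thm}

We follow the strategy by which Genzmer and Teyssier \cite{GT} obtained non-algebraizable saddle-node foliations. One finds an invariant which is an arbitrary convergent series, one shows that on algebraic objects it depends analytically on finitely many parameters, and one concludes by an ``analytic Baire property''. Their invariant comes from the analytic classification of Martinet and Ramis. Here we need a series $\varphi$ which survives mere homeomorphisms. We therefore build into the singularity five maps of a line to itself. One of them is $\varphi$, and the other four force the coordinate on the line. If the singularity has an algebraic model, then $\varphi$ is an algebraic germ read in a power of the linearizing chart of another algebraic germ, and such series form only countably many finite-dimensional families.

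Several ingredients have a history. Thom \cite{Tho} discovered that polynomial maps which contract a hypersurface can have numerical moduli for topological equivalence, and Nakai \cite{Na1} extended this to all $n\ge3$, $p\ge2$. Lemma~\ref{lem:rigid} is an elementary relative of the topological rigidity of groups of germs \cite{Na2}. Henry and Parusi\'nski \cite{HP} obtained numerical bi-Lipschitz moduli by comparing the values of a function along nearby polar curves, and Section~\ref{sub:polar} rests on their idea. Loray and Ram\'irez \cite{LR} made the result of \cite{GT} explicit by looking at the field generated by the coefficients. With their device we show that $\varphi(z)=\sum_{j\ge1}z^j/\sqrt j$ gives an example in both theorems.

The condition $p\ge2$ in Theorem~\ref{thm:maps} is necessary by \cite{BPR}. So is the condition $n\ge3$ in Theorem~\ref{thm:lip}, since an analytic function of two variables is a polynomial in suitable analytic coordinates (see \cite{Kuc}). We do not decide whether Theorem~\ref{thm:maps} holds for $n=2$.

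\section{Tame sets and tame series}

All germs are taken at the origin, and all germs of maps send the origin to the origin. We write $\LL:=\C$ if $\K=\C$ and $\LL:=[0,+\infty)$ if $\K=\R$.

\subsection{Tame germs of sets}

We identify $\C^m$ with $\R^{2m}$ and use the basic properties of semialgebraic sets \cite{BCR}. They are stable under closure and projection, they have finitely many connected components, each of which is semialgebraic, and a compact semialgebraic pair has a semialgebraic triangulation.

\begin{defn}
A germ of a subset of $\K^m$ is \emph{tame} if it is represented by a closed semialgebraic subset of an open ball which, when $\K=\C$, is also complex analytic. A continuous germ of a map is \emph{tame} if its graph is.
\end{defn}

Finite unions, intersections and products of tame germs are tame, and so is the closure of the difference of two tame germs. Nash maps are tame. When $\K=\R$ the tame maps are the continuous semialgebraic ones.

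In one variable we have the following classical description. A tame map $(\C,0)\to(\C,0)$ is holomorphic and semialgebraic, hence Nash. A tame homeomorphism of $([0,+\infty),0)$ is a convergent Puiseux series, algebraic over $\R(t)$, with leading term $ct^\rho$ where $c>0$ and $\rho\in\Q_{>0}$. We call $\rho$ its \emph{exponent}. The exponent of a composition is the product of the exponents.

\subsection{The five germs attached to a series}

As in \cite{GT} we work with series having bounded coefficients. The set
\[
\A:=\Big\{\varphi(z)=z+\sum_{j\ge2}\varphi_jz^j\ :\ \varphi_j\in\K,\ \sup_j|\varphi_j|<\infty\Big\}
\]
is a complete metric space for the distance $\sup_j|\varphi_j-\psi_j|$. Put
\[
\lambda:=2\ \text{ if }\K=\R,\qquad\lambda:=1+\sqrt{-1}\ \text{ if }\K=\C.
\]
In both cases $(\lambda-1)^4=1$, and $N:=\lambda^8$ is an integer larger than $1$. To $\varphi\in\A$ we attach
\[
a_0(z)=z,\quad a_1(z)=\frac z\lambda,\quad a_2(z)=\frac z{1+z},\quad a_3(z)=z^2,\quad a_4(z)=\varphi(z),
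\]
and the graphs $\Gamma_i:=\{(a_i(z),z)\}\subset\K^2$. Each $a_i$ maps $(\LL,0)$ to itself.

\begin{defn}\label{def:tame}
The series $\varphi\in\A$ is \emph{tame} if there are a germ of an analytic curve $E\subset\K^2$ containing $\Gamma_0,\dots,\Gamma_4$ and a continuous injective germ $h:(\K,0)\to(\K^m,0)$ such that $(h\times h)(E)$ is tame.
\end{defn}

For an element of $\A$ the word ``tame'' will always have this meaning.

\begin{lem}\label{lem:conj}
If $\varphi$ is tame, there is a germ of homeomorphism $h$ of $(\LL,0)$ such that the five maps $b_i:=h\circ a_i\circ h^{-1}$ are tame.
\end{lem}

\begin{proof}
Take $E$ and $h$ as in Definition~\ref{def:tame}. On a compact neighbourhood of $0$ the map $h$ is a topological embedding. The germ $E\setminus\{0\}$ is a finite disjoint union of punctured branches (half-branches if $\K=\R$), each open and closed in it. The part of $\Gamma_i$ where $z\in\LL\setminus\{0\}$ is one of them. In a small ball its image by $h\times h$ is therefore a union of connected components of $(h\times h)(E)\setminus\{0\}$. Hence
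\[
\Gamma_i':=\{(h(a_i(z)),h(z)):z\in\LL\}
\]
is semialgebraic. When $\K=\C$ it is also a union of irreducible components of $(h\times h)(E)$. So $\Gamma'_i$ is tame, and for $i=0$ we find that $h(\LL)$ is tame.

There is a tame homeomorphism $\gamma:(\LL,0)\to(h(\LL),0)$. If $\K=\R$ we parametrize the half-branch $h(\LL)$ by the distance to the origin. If $\K=\C$ then $h(\LL)$ is an irreducible curve, and we take a Puiseux parametrization in which one coordinate is a power of the parameter. Replace $h$ by $\gamma^{-1}\circ h$. The graph of $b_i$ is then $(\gamma\times\gamma)^{-1}(\Gamma'_i)$, which is tame.
\end{proof}

\section{Analytical Baire property and scarcity of tame series}

This section is devoted to the following result.

\begin{thm}\label{thm:meagre}
The tame series form a meagre subset of $\A$. Moreover:
\begin{enumerate}
\item the coefficients of a tame series generate a finitely generated extension of $\Q$;
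\item only countably many tame series have all their coefficients in $\{0,1\}$.
\end{enumerate}
\end{thm}

\subsection{Finite-dimensional families in $\A$}

We call \emph{analytic family} a sequence $(\Phi_j)_{j\ge2}$ of holomorphic functions on an open set $\Omega\subset\C^d$. Its \emph{range} is the set of $\varphi\in\A$ for which some $\xi\in\Omega$ satisfies $\varphi_j=\Phi_j(\xi)$ for all $j\ge2$. The next statement is the analytic Baire property of \cite{GT}, in a form which covers both fields.

\begin{prop}\label{pro:baire}
The union of the ranges of countably many analytic families is meagre in $\A$.
\end{prop}

\begin{proof}
Each $\Omega$ is a countable union of compact sets. Let $K$ be one of them and let $\A_K$ be the part of the range given by $\xi\in K$. It is closed, because $K$ is compact and the $\Phi_j$ are continuous. The projection
\[
\varphi\longmapsto(\operatorname{Re}\varphi_2,\dots,\operatorname{Re}\varphi_{2d+2})\in\R^{2d+1}
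\]
is open. It sends $\A_K$ into a smooth image of a subset of $\R^{2d}$, which has measure zero. Hence $\A_K$ has empty interior.
\end{proof}

\subsection{Preliminaries}

In the coordinate $w=1/z$ the germs $a_1$ and $a_2$ read $w\mapsto\lambda w$ and $w\mapsto w+1$. Together they determine this coordinate.

\begin{lem}\label{lem:rigid}
Let $H$ be a continuous function with values in $\K$, defined for large $w\in\LL$. Suppose that
\[
H(w+1)=H(w)+1,\qquad H(\lambda w)=\lambda'H(w)
\]
for large $w$, where $\lambda'^{\,8}=N$. Then $H(w)=w$ for large $w$, or else $\K=\C$, $\lambda'=\bar\lambda$ and $H(w)=\bar w$ for large $w$.
\end{lem}

\begin{proof}
Since $|\lambda|>1$, we have on a neighbourhood of infinity independent of $j\ge0$
\[
H(w+\lambda^{-j})=\lambda'^{-j}H(\lambda^jw+1)=H(w)+\lambda'^{-j}.
\]
Let $L:\K\to\K$ be the $\R$-linear map with $L(1)=1$ and, if $\K=\C$, $L(\lambda)=\lambda'$. For every $j\ge1$ the function $H-L$ is invariant under the translation by $N^{-j}$ and, if $\K=\C$, by $\lambda N^{-j}$. These translations generate arbitrarily fine lattices of $\K$. By continuity $H-L$ is locally constant, hence constant near infinity. The constant is zero because $H(Nw)=NH(w)$. This settles the real case.

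In the complex case we get $L(\lambda w)=\lambda'L(w)$, so $L(\lambda^2)=\lambda'^{\,2}$. Applying $L$ to $\lambda^2-2\lambda+2=0$ shows that $\lambda'$ is $\lambda$ or $\bar\lambda$. Accordingly $L$ is the identity or the complex conjugation.
\end{proof}

Let $b$ be a holomorphic germ with $0<|b'(0)|<1$. By Koenigs' theorem there is a unique holomorphic germ $\kappa(t)=t+\cdots$ such that $\kappa\circ b=b'(0)\,\kappa$. We call it the \emph{Koenigs function} of $b$.

\begin{prop}\label{pro:form}
Let $\varphi$ be tame. There are an integer $k\ge1$, a number $c\in\C\setminus\{0\}$ and Nash germs $b,\tilde b:(\C,0)\to(\C,0)$, with $0<|b'(0)|<1$, such that
\begin{equation}\label{eq:form}
\varphi(c\,\kappa^k)=c\,(\kappa\circ\tilde b)^k,
\end{equation}
where $\kappa$ is the Koenigs function of $b$ and the exponents denote ordinary powers.
\end{prop}

\begin{proof}
Let $h$ and $b_i$ be given by Lemma~\ref{lem:conj}. The $b_i$ satisfy all the relations which hold between the $a_i$, and we use three of them. In the coordinate $w$, the commutator of $a_1$ with the translation by $\tau$ is the translation by $(\lambda-1)\tau$. As $(\lambda-1)^4=1$, the germ $a_2$ is a commutator in the group generated by $a_1$ and $a_2$. Moreover
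\[
a_1^{\circ8}\circ a_2=a_2^{\circ N}\circ a_1^{\circ8},\qquad a_3\circ a_1=a_1\circ a_1\circ a_3.
\]

If $\K=\C$ then $b_1$, $b_2$ and $b_4$ are invertible Nash germs. If $\K=\R$, the last relation shows that $b_1$ has exponent $1$, and so does the commutator $b_2$. We then replace $h$ by $h^{1/e}$, where $e$ is a common denominator for the Puiseux series of $b_1$ and $b_2$. This changes $b_i(t)$ into $b_i(t^e)^{1/e}$. The maps $b_1$ and $b_2$ become invertible Nash germs, and $b_4$ remains tame.

In both cases $b_2$ is a commutator different from the identity, so
\[
b_2(t)=t+\beta t^{k+1}+\cdots,\qquad\beta\ne0,\quad k\ge1.
\]
Put $\mu:=b_1'(0)$. The coefficient of $t^{k+1}$ in $b_1^{\circ8}\circ b_2\circ b_1^{\circ-8}=b_2^{\circ N}$ gives $\mu^{-8k}=N$. Hence $0<|\mu|<1$, and $b_1$ has a Koenigs function $\kappa$.

The germ $\kappa\circ b_2\circ\kappa^{-1}$ is the time-one map of a unique formal vector field $\sum_{j\ge k}v_jt^{j+1}\partial_t$, and $v_k=\beta$. The same relation gives $\mu^{-8j}v_j=Nv_j$, so that $v_j=0$ for $j>k$. The derivative of $-1/(k\beta t^k)$ along $\beta t^{k+1}\partial_t$ equals $1$. With $c:=-k\beta$ and $\theta:=c\kappa^k$ we thus have
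\[
\frac1{\theta\circ b_2}=\frac1\theta+1,\qquad\frac1{\theta\circ b_1}=\frac{\mu^{-k}}\theta.
\]
Lemma~\ref{lem:rigid} applies to $H(w):=1/\theta(h(1/w))$ with $\lambda'=\mu^{-k}$. It shows that $\theta\circ h$ is the identity of $\LL$ or the complex conjugation.

Suppose it is the identity. From $b_4\circ h=h\circ\varphi$ we get $\theta\circ b_4=\varphi\circ\theta$ on $(\LL,0)$. When $\K=\R$ this gives
\[
\kappa\circ b_4=\kappa\cdot\Big(\frac{\varphi\circ\theta}\theta\Big)^{1/k},
\]
so the algebraic function $b_4$ is analytic at $0$, that is, Nash. Thus \eqref{eq:form} holds with $b=b_1$ and $\tilde b=b_4$. If $\theta\circ h$ is the complex conjugation we obtain the same identity for the series $z+\sum\bar\varphi_jz^j$, and we conjugate all the coefficients.
\end{proof}

\subsection{Tame series are meagre: proof of Theorem \ref{thm:meagre}}

We first recall why Nash germs come in countably many polynomial families. Let $b$ be a root of an irreducible polynomial $M(t,Y)$ and let $e$ be the order of $\partial_YM(t,b(t))$, which is finite. Fix $m>e$ and write $b=J+t^my$, where $J$ is the Taylor polynomial of order $m$ and $y(0)=0$. By Taylor's formula $M(t,J)=O(t^{m+e+1})$, and $\partial_YM(t,J)$ has order $e$. Hence
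\[
\Psi(t,Y):=t^{-m-e}M(t,J+t^mY)
\]
is a polynomial with $\Psi(0,0)=0$ and $\partial_Y\Psi(0,0)\ne0$. We scale it so that $\partial_Y\Psi(0,0)=1$. Solving $\Psi(t,y)=0$ term by term expresses each Taylor coefficient of $b$ as a universal polynomial over $\mathbb Z$ in the coefficients of $J$ and $\Psi$.

Apply this to the germs $b$ and $\tilde b$ of Proposition~\ref{pro:form}. Fix $k$, the two integers $m$ and the degrees of the two polynomials $\Psi$. There are countably many choices. Let $\xi\in\C^d$ list the number $c$ and the free coefficients of the four polynomials. One of these is $\mu=b'(0)$, and we set
\[
\Omega:=\{\xi:c\ne0,\ 0<|\mu|<1\}.
\]
The equation $\kappa\circ b=\mu\kappa$ determines the coefficient of $t^j$ in $\kappa$ from the previous ones, through a division by $\mu-\mu^j$. By \eqref{eq:form},
\[
\varphi_j=c^{1-j}\times\text{the coefficient of $t^{kj}$ in }(\kappa\circ\tilde b\circ\kappa^{-1})^k.
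\]
The right-hand side is a rational function $\Phi_j(\xi)$ with rational coefficients and without poles on $\Omega$. So every tame series lies in the range of one of countably many analytic families, and Proposition~\ref{pro:baire} gives the first assertion.

The $\varphi_j$ belong to $\Q(\xi)$, and a subfield of a finitely generated field is finitely generated. This proves (1). Finally the equations $\Phi_j(\Phi_j-1)=0$, $j\ge2$, define an analytic subset of $\Omega$. It has countably many connected components, and every $\Phi_j$ is constant on each of them. This proves (2).\qed

\section{Invariance of the series and proof of the main theorems}

From now on $n\ge3$ and $p\ge2$. The coordinates of $\K^n$ are $(x,y,z,\bs)$ with $\bs=(s_1,\dots,s_{n-3})$. We identify $\K$ with the $z$-axis $\Delta$. To each $\varphi\in\A$ we associate a map and a function.

For the map, put
\[
Q:=x\,s_1\cdots s_{n-3}\prod_{j=0}^4(y-jx),\qquad L_i:=\prod_{0\le j\le4,\ j\ne i}\frac{y-jx}{i-j}\quad(0\le i\le4),
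\]
and
\begin{equation}\label{eq:f}
f_\varphi:=\Big(Q\,x^4,\ Q\sum_{i=0}^4a_i(z)L_i(x,y),\ 0,\dots,0\Big).
\end{equation}

For the function, let $T$ be the Chebyshev polynomial of degree $11$. The polynomial $T+3$ has ten simple real critical points. It takes the value $2$ at five of them and the value $4$ at the other five. Perturb it by a polynomial of degree at most $9$. The differential of the ten critical values with respect to the perturbation is the evaluation at the ten critical points, which is an isomorphism. By the inverse function theorem there is a $\K$-analytic family of such perturbed polynomials $P_z$, with $P_0=T+3$, whose critical values are
\[
2\ \text{ (five times)},\qquad4+a_0(z),\ \dots,\ 4+a_4(z).
\]
We set
\begin{equation}\label{eq:g}
g_\varphi:=y^{22}P_z(x/y^2)+s_1^2+\dots+s_{n-3}^2.
\end{equation}
This is a polynomial in $x,y,\bs$ whose coefficients are analytic in $z$.

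\begin{prop}\label{pro:maps}
\mbox{}
\begin{enumerate}
\item If $f_\varphi$ is topologically equivalent to a tame germ, then $\varphi$ is tame.
\item Given $\psi\in\A$, only finitely many $\varphi\in\A$ are such that $f_\varphi$ is topologically equivalent to $f_\psi$.
\end{enumerate}
\end{prop}

\begin{prop}\label{pro:lip}
If $g_\varphi$ is bi-Lipschitz equivalent to a Nash germ, then $\varphi$ is tame.
\end{prop}

We first deduce the two theorems, and then prove the propositions in turn.

\subsection{Proof of Theorems \ref{thm:maps} and \ref{thm:lip}}

Since $\A$ is complete, Theorem~\ref{thm:meagre} and Baire's theorem show that the series which are not tame contain a dense $G_\delta$ subset of $\A$. By part (2) of that theorem there is a continuum of them. For such a series, $f_\varphi$ is not topologically equivalent to any tame germ by Proposition~\ref{pro:maps}(1). This excludes Nash germs and, when $\K=\R$, all continuous semialgebraic germs. By Proposition~\ref{pro:maps}(2) these maps fall into a continuum of topological classes. Theorem~\ref{thm:maps} follows. For the same series, Proposition~\ref{pro:lip} gives Theorem~\ref{thm:lip}.\qed

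\medskip
The square roots of the positive integers generate an infinite algebraic extension of $\Q$. By Theorem~\ref{thm:meagre}(1) the series $\sum_{j\ge1}z^j/\sqrt j$ is not tame, so it provides the explicit examples announced in the introduction.

\subsection{The fibres of $f_\varphi$ near its zero set}

To a continuous germ $F$ on $(\K^n,0)$ we attach the germ of set
\[
\mathcal R(F):=\overline{\{(\bu,\bv):F(\bu)=F(\bv)\ne0\}}\subset\K^n\times\K^n.
\]
It is tame if $F$ is. If $F\circ h=\ell\circ f$ is a topological equivalence, then
\begin{equation}\label{eq:inv}
F^{-1}(0)=h(f^{-1}(0)),\qquad\mathcal R(F)=(h\times h)(\mathcal R(f)).
\end{equation}

The zero set of $f_\varphi$ is $Z:=\{Q=0\}$. It is a union of hyperplanes whose common intersection is $\Delta$. When $\K=\R$, a \emph{face} of $Z$ is a non-empty subset of $Z$ obtained by prescribing the sign ($+$, $-$ or $0$) of every linear factor of $Q$. Faces are convex cones, and $\Delta$ is one of them. For $0\le i\le4$ we put
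\[
S_i:=\begin{cases}
\{y=ix,\ x\,s_1\cdots s_{n-3}\ne0\}&\text{if }\K=\C,\\
\{y=ix,\ x>0,\ s_1>0,\dots,s_{n-3}>0\}&\text{if }\K=\R.
\end{cases}
\]
Thus $S_i$ is one hyperplane of $Z$ with the others removed in the complex case, and a face in the real case.

\begin{lem}\label{lem:graph}
For $0\le i\le4$ we have the equality of germs
\[
\overline{\mathcal R(f_\varphi)\cap(S_0\times S_i)}\cap(\Delta\times\Delta)=\Gamma_i.
\]
\end{lem}

\begin{proof}
On $\{x\ne0\}$ write $f_\varphi=(A,Ar,0,\dots,0)$ with
\[
A:=Qx^4,\qquad r:=x^{-4}\sum_ja_j(z)L_j(x,y).
\]
The condition $f_\varphi(\bu)=f_\varphi(\bv)\ne0$ means that $A(\bu)=A(\bv)\ne0$ and $r(\bu)=r(\bv)$. On $S_j$ we have $r=a_j(z)$.

Let $\bu\in S_0$ and $\bv\in S_i$ be close to the origin. If $(\bu,\bv)\in\mathcal R(f_\varphi)$, the continuity of $r$ at these two points gives $z(\bu)=a_i(z(\bv))$. Conversely assume this equality, and suppose first that $z(\bv)\ne0$. The function $A$ vanishes to order one along $S_i$, and $a_i'(z(\bv))\ne0$. So $(A,r)$ is a submersion at $\bv$, and likewise at $\bu$. Hence for small $\varepsilon>0$ it takes the value $(\varepsilon,r(\bu))$ at points which tend to $\bu$, and at points which tend to $\bv$, as $\varepsilon\to0$. Therefore $(\bu,\bv)\in\mathcal R(f_\varphi)$. The case $z(\bv)=0$ follows because $\mathcal R(f_\varphi)$ is closed.

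So $\mathcal R(f_\varphi)\cap(S_0\times S_i)$ is defined in $S_0\times S_i$ by the single equation $z(\bu)=a_i(z(\bv))$. Its closure meets $\Delta\times\Delta$ along $\Gamma_i$.
\end{proof}

\begin{lem}\label{lem:strata}
Let $h$ be a germ of homeomorphism of $(\K^n,0)$ such that $h(Z)$ is tame. If $\K=\C$, the image of each hyperplane of $Z$ is tame. If $\K=\R$, the image of each face is semialgebraic. If $h(Z)=Z$, then $h$ permutes the germs of the hyperplanes, respectively of the faces.
\end{lem}

\begin{proof}
Choose a representative $h:U\to U'$ where $U'$ is a small ball centred at $0$. Put $Z_U:=Z\cap U$ and $Z':=h(Z_U)$.

Let $\K=\C$. By invariance of dimension the analytic set $Z'$ has pure dimension $n-1$. The closed set $\Sigma:=\operatorname{Sing}Z_U\cup h^{-1}(\operatorname{Sing}Z')$ has topological dimension at most $2n-4$. In a connected manifold of dimension $2n-2$, such a set is nowhere dense and has a connected complement. Hence the irreducible components of $Z_U$ are the closures of the connected components of $Z_U\setminus\Sigma$, and the same holds for $Z'$ and $h(\Sigma)$. So $h$ maps irreducible components to irreducible components, and the image of a hyperplane is a union of irreducible components of $Z'$. These are finite in number and semialgebraic, being the closures of the connected components of the regular part of $Z'$.

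Let $\K=\R$. For $\bu\in Z_U$ let $\chi(\bu)$ be the least integer $m$ such that $\bu$ has arbitrarily small neighbourhoods $V$ for which $V\setminus Z$ has $m$ connected components. It equals the number of regions into which the hyperplanes of $Z$ through $\bu$ divide $\R^n$. Thus $\chi$ is constant on each face, and strictly larger on the other faces in its closure. Each face is therefore open and closed in a level set of $\chi$. The function $\chi':=\chi\circ h^{-1}$ has the same definition in terms of $Z'$, and depends only on the local topological type of the pair $(U',Z')$. So it is constant on the open simplices of a semialgebraic triangulation of $\overline{U'}$ compatible with $Z'$, and its level sets are semialgebraic. The image of a face is a union of connected components of such a level set, hence semialgebraic.

If $h(Z)=Z$, we have shown that each hyperplane, or face, is sent onto a union of hyperplanes, or faces, and that none occurs in two such unions. As there are finitely many of them, $h$ permutes them.
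\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:maps}]
(1) Let $F\circ h=\ell\circ f_\varphi$ with $F$ tame. By \eqref{eq:inv} the germ $h(Z)$ is tame, and Lemma~\ref{lem:graph} gives
\begin{equation}\label{eq:image}
(h\times h)(\Gamma_i)=\overline{\mathcal R(F)\cap(h(S_0)\times h(S_i))}\cap(h(\Delta)\times h(\Delta)).
\end{equation}
By Lemma~\ref{lem:strata} the germ $h(\Delta)$ is tame. By the same lemma $h(S_0)\times h(S_i)$ is semialgebraic if $\K=\R$, and is the difference of two tame germs if $\K=\C$. So the right-hand side of \eqref{eq:image} is tame. Definition~\ref{def:tame} is satisfied by $E=\Gamma_0\cup\dots\cup\Gamma_4$ and the restriction of $h$ to $\Delta$.

(2) For each $\varphi$ such that $f_\varphi$ is equivalent to $f_\psi$, choose an equivalence. It induces a permutation of the hyperplanes or faces of $Z$, and it is enough to show that this permutation determines $\varphi$. If $\varphi$ and $\tilde\varphi$ give the same one, there is an equivalence $f_{\tilde\varphi}\circ h=\ell\circ f_\varphi$ in which $h$ preserves $\Delta$ and every $S_i$. By \eqref{eq:image} and Lemma~\ref{lem:graph}, the restriction of $h$ to $\Delta$ commutes with $a_1$, $a_2$, $a_3$ and conjugates $\varphi$ to $\tilde\varphi$. Since it commutes with $a_3$ it preserves $\LL$. Lemma~\ref{lem:rigid}, applied to $H(w)=1/h(1/w)$ with $\lambda'=\lambda$, shows that $h$ is the identity on $(\LL,0)$. Hence $\tilde\varphi=\varphi$.
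\end{proof}

\subsection{Polar pairs of $g_\varphi$}\label{sub:polar}

Let $G$ be an analytic function near $0\in\K^n$ and let $\bo$ be a zero of $G$. A \emph{polar pair} of $G$ at $\bo$ is a sequence of pairs of points $(\bu,\bv)\to(\bo,\bo)$ along which $G(\bu)\ne0$ and
\begin{equation}\label{eq:polar}
|\nabla G(\bu)|+|\nabla G(\bv)|=o\big(|G(\bu)|^{10/11}\big),\qquad|\bu-\bv|=o\big(|G(\bu)|^{1/22}\big).
\end{equation}
We omit the index of the sequence. Let $\Lambda(G)$ be the set of triples $(\bo,\bo',c)\in\K^n\times\K^n\times\K$ for which there are polar pairs $(\bu,\bv)$ at $\bo$ and $(\bu',\bv')$ at $\bo'$ with
\[
G(\bu)=G(\bu'),\qquad G(\bv)=G(\bv'),\qquad G(\bv)/G(\bu)\to c.
\]

\begin{lem}\label{lem:Lambda}
If $G$ is Nash and $B$ is a small ball centred at $0$, then $\Lambda(G)$ is a closed semialgebraic subset of $B\times B\times\K$. It is complex analytic when $\K=\C$.
\end{lem}

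\begin{proof}
Consider the set of $(\bu,\bv,\bu',\bv')\in B^4$ with $G(\bu)=G(\bu')\ne0$ and $G(\bv)=G(\bv')$. Over it, take the graph of the function $c=G(\bv)/G(\bu)$ together with all the quotients
\[
\frac{(\partial_jG(\mathbf w))^{11}}{G(\bu)^{10}}\quad(\mathbf w=\bu,\bv,\bu',\bv'),\qquad\frac{(u_j-v_j)^{22}}{G(\bu)},\qquad\frac{(u'_j-v'_j)^{22}}{G(\bu)},
\]
for $1\le j\le n$. This graph is the difference of two sets defined by Nash equations. Its closure is semialgebraic, and complex analytic if $\K=\C$. The set $\Lambda(G)$ is the part of this closure where the quotients vanish, $G(\bu)=0$, $\bu=\bv$ and $\bu'=\bv'$.
\end{proof}

\begin{lem}\label{lem:polar}
Let $g=g_\varphi$, considered near the origin.
\begin{enumerate}
\item If $(\bu,\bv)$ is a polar pair of $g$ at $\bo$, then $\bo$ is a point $z$ of $\Delta$. Along a subsequence, $g(\bv)/g(\bu)$ tends to a quotient of two critical values of $P_z$.
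\item If $a_i(z)=a_j(z')$, then $(z,z',2+a_i(z)/2)\in\Lambda(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $g_0:=y^{22}P_z(x/y^2)$ and $\rho:=|x|^{1/2}+|y|$. Give $x$ the weight $2$ and $y$ the weight $1$. Then $g_0$ is homogeneous of degree $22$, and $\partial_xg=\partial_xg_0$ is homogeneous of degree $20$.

Since $2|\bs|\le|\nabla g|$, condition \eqref{eq:polar} gives $g-g_0=o(|g(\bu)|)$ at both $\bu$ and $\bv$. In particular $g(\bu)=O(\rho(\bu)^{22})$, so that
\[
\partial_xg_0(\bu)=o(\rho(\bu)^{20}).
\]
Along a subsequence the value of $(x/\rho^2,y/\rho)$ at $\bu$ tends to a point $(x_*,y_*)\ne(0,0)$, and $\partial_xg_0(x_*,y_*,z(\bo))=0$. As $\partial_xg_0(x,0,z)$ is a non-zero multiple of $x^{10}$, we have $y_*\ne0$. Thus $x(\bu)/y(\bu)^2$ tends to a critical point of $P_{z(\bo)}$, and $g(\bu)/y(\bu)^{22}$ tends to the corresponding critical value, which is not zero. Since $g(\bu)\to0$, the coordinates $y$, $x$ and $\bs$ of $\bu$ tend to $0$. Hence $\bo\in\Delta$.

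The second condition in \eqref{eq:polar} now gives $y(\bv)/y(\bu)\to1$. So $g(\bu)=O(\rho(\bv)^{22})$ and $\partial_xg_0(\bv)=o(\rho(\bv)^{20})$. By the same argument $g(\bv)/y(\bv)^{22}$ tends to a critical value of $P_{z(\bo)}$ along a further subsequence.

(2) Let $\zeta$ and $\zeta_i$ be critical points of $P_z$ with values $2$ and $4+a_i(z)$. For $y\to0$, $y\ne0$, take
\[
\bu=(\zeta y^2,y,z,0),\qquad\bv=(\zeta_iy^2,y,z,0).
\]
Then $g(\bu)=2y^{22}$ and $g(\bv)=(4+a_i(z))y^{22}$. At both points $\partial_xg=0$ and $\nabla g=O(y^{21})$, while $\bu-\bv=O(y^2)$. So this is a polar pair at $z$. The same construction with $z'$, $j$ and the same $y$ gives a polar pair at $z'$ along which $g$ takes the same values.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lip}]
Let $G\circ h=\ell\circ g$, where $g=g_\varphi$, the germ $G$ is Nash, and $h$, $\ell$ are bi-Lipschitz. The function $|G\circ h|$ is comparable to $|g|$. The norm of the gradient is the upper limit of the moduli of the difference quotients, so $|\nabla G|\circ h$ is comparable to $|\nabla g|$. Hence $h$ induces a bijection between the polar pairs of $g$ and those of $G$, and it respects equalities between values. Moreover there is $D\ge1$ such that
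\begin{equation}\label{eq:D}
\frac1D\,\Big|\frac{g(\bv)}{g(\bu)}-1\Big|\le\Big|\frac{G(h(\bv))}{G(h(\bu))}-1\Big|\le D\,\Big|\frac{g(\bv)}{g(\bu)}-1\Big|.
\end{equation}

A quotient $q$ of two critical values of $P_z$ is of one of two kinds. Either $q=1+O(z)$, or $q=(2+a_i(z)/2)^{\pm1}$ for some $i$. For small $z$ we have $|q-1|\le1/(6D^2)$ in the first case and $1/3\le|q-1|\le2$ in the second. By Lemma~\ref{lem:polar}(1) and \eqref{eq:D}, if the ball $B$ is small enough then every $(\bo,\bo',c)\in\Lambda(G)$ over $B\times B$ satisfies
\[
|c-1|\le\frac1{6D}\qquad\text{or}\qquad\frac1{3D}\le|c-1|\le2D.
\]
The part $\Lambda^+$ where the second alternative holds is open and closed in $\Lambda(G)$, and its projection to $B\times B$ is proper. By Lemma~\ref{lem:Lambda} the image $E'$ of this projection is closed and semialgebraic. When $\K=\C$ it is analytic, by Remmert's proper mapping theorem. So $E'$ is tame.

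We claim that $E'=(h\times h)(E)$ as germs, where
\[
E:=\Big\{(z,z')\in\Delta\times\Delta:\prod_{i,j}\big(a_i(z)-a_j(z')\big)=0\Big\}.
\]
Take a point of $\Lambda^+$ and pull back its two polar pairs by $h$. By Lemma~\ref{lem:polar}(1) they converge to points $z$ and $z'$ of $\Delta$. Along a subsequence their common ratio tends to a number $q$ which is a quotient of critical values both for $P_z$ and for $P_{z'}$. By \eqref{eq:D} it is of the second kind for both. The exponent $\pm1$ is the same for $z$ and $z'$, since $q$ is close to $2$ or to $1/2$ according to this exponent. Hence $a_i(z)=a_j(z')$ for some $i$ and $j$.

Conversely let $(z,z')\in E$. Push forward by $h$ the polar pairs of Lemma~\ref{lem:polar}(2). By \eqref{eq:D} their ratio has a subsequential limit $c$ with $|c-1|\ge1/(3D)$. So $(h(z),h(z'))\in E'$, which proves the claim.

Since $a_0$ is the identity, the analytic curve $E$ contains $\Gamma_0,\dots,\Gamma_4$. Therefore $\varphi$ is tame.
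\end{proof}

\end{document}
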